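# Laplace-based Feedback Coding and the Reliability Function of the Gaussian Channel under a Peak Energy Constraint

Claude

*Autonomous unpublished manuscript*

**Abstract.** We apply a Quasi-posterior, resembling the one that Casini and Perron (2021) proposed for dating a structural break, to a problem in information theory. The problem is to find the best error exponent of block codes for the white Gaussian noise channel with noiseless feedback, when every transmission must respect the energy budget. This exponent was known at rate zero and above the critical rate. We prove that it equals Shannon's sphere-packing exponent at every rate below capacity. The encoder exponentiates the least-squares criterion, multiplies it by a data-dependent weight, and chooses its signals from the median and a highest density region of the resulting distribution. With only $T$ rounds of transmission, whatever the block length, it comes within $O(T^{-1/2})$ of the optimal exponent. We also obtain the exponent at all rates when the bandwidth is unlimited.

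## 1 Introduction

Casini and Perron (2021), henceforth CP, estimate a break date by integrating the least-squares criterion instead of maximizing it. Following Chernozhukov and Hong (2003), they exponentiate the criterion and normalize it into a Quasi-posterior. They also weight it by a Quasi-prior computed from the same data, whose influence persists in the limit. In this paper we use a similar construction to choose the signals of a communication system.

To fix ideas, suppose that one of $e^{nR}$ messages is sent through the channel $Y_i=X_i+e_i$, $i=1,\ldots,n$, with standard normal errors. The transmitter sees past outputs, and $\sum_i X_i^2\le nP$ must hold whatever the noise. The problem is to 1) find the largest exponential rate at which the error probability can decay, called the reliability function, and 2) find how often the feedback must be consulted to approach it.

Without feedback, Shannon (1959) showed that the reliability function is at most the sphere-packing exponent $E_{\rm sp}(R)$, with equality between a critical rate $R_{\rm cr}$ and the capacity. At rate zero it is only $P/4$, whereas $E_{\rm sp}(0)=P/2$. With feedback and a constraint on the *expected* energy, the error probability can decay faster than any exponential [cf. Schalkwijk and Kailath (1966) and Gallager and Nakiboğlu (2010)]. The peak constraint removes this effect [cf. Wyner (1968) and Shepp et al. (1969)]. Pinsker (1968) showed that the sphere-packing bound then remains valid, and that feedback attains $P/2$ at rate zero. Later work has examined noisy feedback at rate zero [cf. Burnashev and Yamamoto (2012) and Xiang and Kim (2013)]. To our knowledge, the reliability function with noiseless feedback has not been determined at any rate in $(0,R_{\rm cr})$.

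We show that it equals $E_{\rm sp}(R)$ throughout this interval. With respect to 2), codes with $T$ rounds lose at most a constant times $T^{-1/2}$ in the exponent. Any number of rounds that tends to infinity with $n$, however slowly, is therefore enough.

The main idea is as follows. At low rates, a random code fails because of a few strong competitors to the true message, while it handles the many weak ones as well as possible. A Quasi-posterior separates the two groups. The strong competitors form its highest density region (HDR). They receive signals chosen so that the Quasi-posterior mean of all signals is zero, and the other messages receive random codewords. For this to work, no message may have mass above one half, and the masses in the HDR must change slowly. Our Quasi-prior is designed to secure both properties.

This paper relates to several earlier contributions. From CP we take the Quasi-posterior viewpoint and terminology; they too use a data-dependent weight, the median and the HDR. Our weight differs from theirs and we use none of their theorems. Coding from the posterior median goes back to Horstein (1963), and centering the signals to Schalkwijk (1968). Tempered posteriors appear in the feedback codes of Zigangirov (1970), D'yachkov (1975), Burnashev (1988) and Nakiboğlu and Zheng (2009). Those papers and Berlekamp (1964) concern finite alphabets, as does the recent preprint arXiv:2612.28071, on which we do not rely. The function that tracks our error probability is an optimized certainty equivalent in the sense of Ben-Tal and Teboulle (1986). Capped weights are familiar in online learning [cf. Warmuth and Kuzmin (2008)].

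Section 2 describes the setting and Section 3 reviews the sphere-packing bound. Section 4 constructs the code. Section 5 gives the reliability function, which Section 6 evaluates numerically. Section 7 concludes. The proofs are collected in the Appendix.

## 2 The Statistical Setting

Logarithms are natural. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and inner product, $u_+$ for $\max\{u,0\}$, and $\triangleq$ for a definition. The letter $K$ denotes finite constants that depend only on $P$ and $R$.

### 2.1 The Model

A message $m$ is uniform on $\{1,\ldots,M\}$. The receiver observes
$$
Y_i=X_i+e_i,\qquad X_i=x_i(m,Y_1,\ldots,Y_{i-1}),\qquad i=1,\ldots,n,
$$
where the $e_i$ are i.i.d. $\mathscr N(0,1)$ and independent of $m$. A code consists of the Borel maps $x_i$ and a Borel decoder $\widehat m(Y_1,\ldots,Y_n)$.

**Assumption 2.1.** $\sum_{i=1}^n x_i(m,y_1,\ldots,y_{i-1})^2\le\mathcal E$ for every $m$ and every $y\in\mathbb R^n$.

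**Definition 2.1.** A code has $T$ *rounds* if $\{1,\ldots,n\}$ is divided in advance into $T$ consecutive blocks, and the inputs in each block depend only on $m$ and the outputs of earlier blocks. We denote by $\mathsf P_T(n,M,\mathcal E)$ the infimum of $\mathbb P(\widehat m\ne m)$ over such codes satisfying Assumption 2.1.

Thus $T=1$ means no feedback and $T=n$ means unrestricted feedback. The quantity $\mathsf P_T$ is nonincreasing in $T$ and $\mathcal E$. It is nondecreasing in $M$, since one may discard the messages with the largest error probabilities. With $M_n\triangleq\lceil e^{nR}\rceil$, the reliability function is
$$
E_{\rm fb}(R)\triangleq\lim_{n\to\infty}-n^{-1}\log\mathsf P_n(n,M_n,nP).
$$
The existence of the limit is part of our result. The capacity is $C\triangleq\frac12\log(1+P)$.

### 2.2 The Least-Squares Decoder

In our codes, message $m$ is represented in round $t$ by a vector $v_{m,t}$ of fixed norm $A$, which depends on the earlier outputs. Let $\mathbf Y_t$ be the output vector of that round, and put
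$$
Q_m^{(t)}\triangleq\sum_{j\le t}\langle\mathbf Y_j,v_{m,j}\rangle,\qquad Q_m^{(0)}\triangleq0 .
$$
The least-squares decoder $\widehat m$ maximizes $Q_m^{(T)}$, with ties going to the smallest index. Let $\mathbb E_0$ denote expectation when the outputs are i.i.d. standard normal. Relative to that law, the outputs under message $m$ have density $\exp(Q_m^{(T)}-TA^2/2)$. Hence
$$
\mathbb P(\widehat m\neq m)=\frac{e^{-TA^2/2}}{M}\,\mathbb E_0\Big[\sum_{m\ne\widehat m}\exp\big(Q_m^{(T)}\big)\Big].\tag{2.1}
$$

## 3 Asymptotic Results on the Sphere-Packing Bound

### 3.1 The Bound

For $0<R<C$, let $\beta\triangleq(1-e^{-2R})^{1/2}$, and let $r>1$ be the positive root of
$$
r^2-1=r\beta\sqrt P.\tag{3.1}
$$
Shannon's sphere-packing exponent is
$$
E_{\rm sp}(R)\triangleq\frac P2+R-\frac{r\beta\sqrt P}{2}-\log r.\tag{3.2}
$$
We shall also need
$$
\gamma(R)\triangleq(1-r^{-2})\,e^{2R}/P.\tag{3.3}
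$$
Since $r$ increases with $R$ and $r^2=1+P$ at $R=C$, the function $\gamma(R)$ increases from $0$ to $1$ on $(0,C)$. The critical rate is the point where it equals $1/2$.

**Proposition 3.1.** *(i) For $0<R<C$ and all large $n$,*
$$-\log\mathsf P_n(n,M_n,nP)\le nE_{\rm sp}(R)+K\sqrt n .$$
*(ii) For $0<\varrho<1/2$,*
$$
\limsup_{\mathcal E\to\infty}\,-\mathcal E^{-1}\log\inf_n\mathsf P_n\big(n,\lceil e^{\varrho\mathcal E}\rceil,\mathcal E\big)\le\tfrac12\big(1-\sqrt{2\varrho}\big)^2 .
$$

We claim no novelty for this bound [cf. Pinsker (1968)]. The Appendix gives a proof by the change-of-channel argument of Haroutunian (1977).

### 3.2 Comparison with Other Approaches

The random-coding argument of Gallager (1965) reaches $E_{\rm sp}(R)$ only when $\gamma(R)\ge1/2$. Pinsker's zero-rate result concerns a subexponential number of messages. The intermediate range requires one code to deal at once with exponentially many weak competitors and a few strong ones.

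It is natural to bound the sum in (2.1) by $(\sum_m e^{\gamma Q_m})^{1/\gamma}$, which corresponds to a Quasi-posterior with a flat Quasi-prior. But this quantity is at least $\sum_m e^{Q_m}$, so the resulting bound is at least one for every code. The contribution of the leading message has to be discounted. This is the role of the weight introduced next.

## 4 Laplace-based Coding

### 4.1 The Quasi-posterior

Fix $M\ge3$, $\gamma\in(0,1)$ and $\epsilon>0$. Define
$$
f_0(u)\triangleq\frac\gamma2\,e^{\gamma\min\{u,0\}},\qquad f_1(u)\triangleq\min\Big\{\epsilon u_+,\frac{1-\gamma}{2}\Big\},\qquad f\triangleq f_0+f_1 .
$$
The function $f$ is continuous and positive. It increases strictly up to $u^*\triangleq(1-\gamma)/(2\epsilon)$ and equals $1/2$ from there on. Let $F_0$, $F_1$ and $F$ be the integrals of $f_0$, $f_1$ and $f$ from $-\infty$.

**Definition 4.1.** For $Q\in\mathbb R^M$, let $\nu$ solve $\sum_m f(Q_m-\nu)=1$, and put $u_m\triangleq Q_m-\nu$. The *Quasi-prior* and the *Quasi-posterior* are
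$$
\pi_m\triangleq e^{-\gamma u_m}f(u_m),\qquad p_m\triangleq\frac{e^{\gamma Q_m}\pi_m}{\sum_j e^{\gamma Q_j}\pi_j}=f(u_m).
$$

The Quasi-prior is flat on the messages whose criterion lies below $\nu$. Above that level it cancels the exponential, so that $p_m$ responds to $Q_m$ with slope at most $\epsilon$. The role of the logarithm of the normalizing constant is played by
$$
\Psi(Q)\triangleq\min_{w\in\mathbb R}\Big\{w+\sum_mF(Q_m-w)\Big\}.\tag{4.1}
$$

**Lemma 4.1.** *(i) The level $\nu$ is unique, is continuous in $Q$, and attains the minimum in (4.1). Moreover $0<p_m\le1/2$, and at most $2/\gamma$ messages have $u_m\ge0$.*

*(ii) $\Psi(Q+\Delta)\le\Psi(Q)+\max_m\Delta_m$ for every $\Delta\in\mathbb R^M$.*

*(iii) $\Psi(0)\le\gamma^{-1}\log M+1/2$.*

*(iv) If $\widehat m$ maximizes $Q_m$, then $\sum_{m\ne\widehat m}e^{Q_m}\le(2/\gamma)\exp\{\Psi(Q)+1/(2\epsilon)\}$.*

By (2.1) and part (iv), it suffices to control the growth of $e^{\Psi}$ from one round to the next.

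### 4.2 Highest Density Regions and the Construction of the Code

Let $j$ be the smallest index with $p_1+\cdots+p_j>1/2$. This is a median of the Quasi-posterior, that is, a Laplace-type estimate under absolute loss. It divides the messages into the three groups $\{m<j\}$, $\{j\}$ and $\{m>j\}$, each of mass at most one half.

**Lemma 4.2.** *There are unit vectors $\omega_1,\ldots,\omega_M\in\mathbb R^2$, constant on each group and Borel in $Q$, such that $\sum_mp_m\omega_m=0$.*

Fix $A>0$ and an integer $d\ge2$, and set $b\triangleq4A^2+d+2$. Each round uses the channel $d+2$ times. Let the vectors $\xi_{m,t}$ be independent and uniform on the sphere of radius $A$ in $\mathbb R^d$. They are drawn in advance and known to both sides.

**Algorithm 1 (Round $t$ of the Laplace-based code).**

1. Compute $u_m$, $p_m$ and $\omega_m$ from $Q^{(t-1)}$.
2. Form the region $H\triangleq\{m:u_m>3b\}$. Since $p_m$ is nondecreasing in $u_m$, this is an HDR of the Quasi-posterior, up to ties.
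3. Put $D\triangleq\sum_{m\notin H}p_m$, $\ \bar\omega\triangleq D^{-1}\sum_{m\notin H}p_m\omega_m$ and $\lambda\triangleq(1-|\bar\omega|^2)^{1/2}$. If $D=0$, take $\bar\omega=0$.
4. If the message is $m$, send the following vector in $\mathbb R^2\times\mathbb R^d$:
$$
v_{m,t}=\begin{cases}(A\omega_m,\,0),&m\in H,\\ (A\bar\omega,\,\lambda\xi_{m,t}),&m\notin H.\end{cases}
$$

Every signal has norm exactly $A$, so Assumption 2.1 holds with $\mathcal E=TA^2$.

### 4.3 Theoretical Results on the Code

For $\xi$ uniform on the sphere of radius $A$ in $\mathbb R^d$ and $Z\sim\mathscr N(0,I_d)$, define
$$
g(y)\triangleq\mathbb E\,e^{\gamma\langle y,\xi\rangle},\qquad\Lambda\triangleq\mathbb E\big[g(Z)^{1/\gamma}\big].
$$
The factor $\Lambda$ is the one that appears in Gallager's random-coding bound. The next result is the central step. It shows that $e^\Psi$ grows by essentially this factor for every $\gamma\in(0,1)$, however concentrated the Quasi-posterior may be.

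**Proposition 4.1.** *Fix $Q\in\mathbb R^M$ and let $v_1,\ldots,v_M$ be the signals of Algorithm 1. Let $\mathbf Y\sim\mathscr N(0,I_{d+2})$ be independent of the vectors $\xi_m$, and put $\Delta_m\triangleq\langle\mathbf Y,v_m\rangle$. Then*
$$
\mathbb E\exp\{\Psi(Q+\Delta)-\Psi(Q)\}\le\Lambda\exp\{(3+32\epsilon b^2)/\gamma\}.
$$

Iterating this inequality and choosing $\epsilon$ gives a bound for finite block lengths.

**Theorem 4.1.** *For all $\gamma\in(0,1)$, $A>0$ and integers $d\ge2$, $T\ge1$, $M\ge3$,*
$$
\log\mathsf P_T\big(T(d+2),M,TA^2\big)\le\Big(\frac1\gamma-1\Big)\log M-T\Big(\frac{A^2}2-\log\Lambda\Big)+\frac{3T}\gamma+8b\sqrt{\frac T\gamma}+\log\frac4\gamma .
$$

**Lemma 4.3.** *Let $0<R<C$, $A^2=dP$ and $\gamma=\gamma(R)$. Then*
$$
\frac{A^2}2-\log\Lambda\ge d\Big[E_{\rm sp}(R)+\Big(\frac1\gamma-1\Big)R\Big]-\frac1\gamma\log\big(6e^{2R}\sqrt d\big).
$$

## 5 The Reliability Function

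**Theorem 5.1.** *Let $P>0$ and $0<R<C$. There is a constant $K$ such that, for all large $n$ and all $1\le T\le n/4$,*
$$
nE_{\rm sp}(R)-K\Big(\frac n{\sqrt T}+T\log n\Big)\le-\log\mathsf P_T(n,M_n,nP)\le nE_{\rm sp}(R)+K\sqrt n .
$$

**Corollary 5.1.** *Let $0<R<C$.*

*(i) $E_{\rm fb}(R)=E_{\rm sp}(R)$. More precisely,*
$$-\log\mathsf P_n(n,M_n,nP)=nE_{\rm sp}(R)+O\big(n^{2/3}(\log n)^{1/3}\big).$$

*(ii) For each fixed $T$,*
$$\liminf_{n\to\infty}-n^{-1}\log\mathsf P_T(n,M_n,nP)\ge E_{\rm sp}(R)-K/\sqrt T .$$

Part (i) answers the first question of the Introduction. Part (ii) answers the second: a prescribed accuracy in the exponent requires a number of rounds that does not grow with the block length.

The next result covers unlimited bandwidth. There the number of channel uses is free, and the rate $\varrho$ is measured per unit of energy.

**Corollary 5.2.** *For $0<\varrho<1/2$,*
$$
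\lim_{\mathcal E\to\infty}-\mathcal E^{-1}\log\inf_n\mathsf P_n\big(n,\lceil e^{\varrho\mathcal E}\rceil,\mathcal E\big)=\tfrac12\big(1-\sqrt{2\varrho}\big)^2 .
$$

Without feedback, the corresponding exponent is $1/4-\varrho$ for $\varrho\le1/8$ [cf. Gallager (1968, Ch. 8)]. Feedback therefore adds exactly $(1/2-\sqrt{2\varrho})^2$, which is positive at every rate below the critical value $1/8$.

## 6 Numerical Evaluation of the Exponents

Table 1 evaluates the closed-form expressions. In the upper panel, the row without feedback is the lower bound of Shannon (1959), which is exact in the first and last columns. In the lower panel both rows are exact. The last column of each panel is the critical rate.

**Table 1: Error exponents with and without feedback**

| $P=1$: rate $R$ | $\downarrow0$ | 0.01 | 0.02 | 0.05 | 0.10 | 0.135 |
|---|---|---|---|---|---|---|
| With feedback | 0.500 | 0.364 | 0.312 | 0.217 | 0.126 | 0.085 |
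| Without feedback | 0.250 | 0.215 | 0.200 | 0.170 | 0.120 | 0.085 |

| Unlimited bandwidth: rate $\varrho$ | $\downarrow0$ | 0.005 | 0.020 | 0.045 | 0.080 | 0.125 |
|---|---|---|---|---|---|---|
| With feedback | 0.500 | 0.405 | 0.320 | 0.245 | 0.180 | 0.125 |
| Without feedback | 0.250 | 0.245 | 0.230 | 0.205 | 0.170 | 0.125 |

## 7 Concluding Remarks

Under a peak energy constraint, noiseless feedback attains the sphere-packing exponent of the Gaussian channel at every rate below capacity. The code is built from a Quasi-posterior whose data-dependent weight caps the largest masses and slows their movement. We do not know whether the order $T^{-1/2}$ is sharp, and the remainder terms in Theorem 5.1 do not match. The code keeps a score for every message, so we make no claim of computational efficiency.

## References

Ben-Tal, A., Teboulle, M., 1986. Expected utility, penalty functions, and duality in stochastic nonlinear programming. *Management Science* 32.

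Berlekamp, E.R., 1964. Block coding with noiseless feedback. Ph.D. thesis, MIT.

Burnashev, M.V., 1988. On the reliability function of a binary symmetrical channel with feedback. *Problems of Information Transmission* 24.

Burnashev, M.V., Yamamoto, H., 2012. On reliability function of Gaussian channel with noisy feedback: zero transmission rate. arXiv:1208.2786.

Casini, A., Perron, P., 2021. Continuous record Laplace-based inference about the break date in structural change models. *Journal of Econometrics* 224. arXiv:1804.00232.

Chernozhukov, V., Hong, H., 2003. An MCMC approach to classical estimation. *Journal of Econometrics* 115.

D'yachkov, A.G., 1975. Upper bounds on the error probability for discrete memoryless channels with feedback. *Problems of Information Transmission* 11.

Fixed-length feedback reliability of finite discrete memoryless channels, 2026. Preprint, arXiv:2612.28071.

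Gallager, R.G., 1965. A simple derivation of the coding theorem and some applications. *IEEE Transactions on Information Theory* 11.

Gallager, R.G., 1968. *Information Theory and Reliable Communication*. Wiley.

Gallager, R.G., Nakiboğlu, B., 2010. Variations on a theme by Schalkwijk and Kailath. *IEEE Transactions on Information Theory* 56.

Haroutunian, E.A., 1977. Lower bound for error probability in channels with feedback. *Problems of Information Transmission* 13.

Horstein, M., 1963. Sequential transmission using noiseless feedback. *IEEE Transactions on Information Theory* 9.

Nakiboğlu, B., Zheng, L., 2009. Upper bounds to error probability with feedback. *IEEE International Symposium on Information Theory*.

Pinsker, M.S., 1968. The probability of error in block transmission in a memoryless Gaussian channel with feedback. *Problems of Information Transmission* 4.

Schalkwijk, J.P.M., 1968. Center-of-gravity information feedback. *IEEE Transactions on Information Theory* 14.

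Schalkwijk, J.P.M., Kailath, T., 1966. A coding scheme for additive noise channels with feedback I: no bandwidth constraint. *IEEE Transactions on Information Theory* 12.

Shannon, C.E., 1959. Probability of error for optimal codes in a Gaussian channel. *Bell System Technical Journal* 38.

Shepp, L.A., Wolf, J.K., Wyner, A.D., Ziv, J., 1969. Binary communication over the Gaussian channel using feedback with a peak energy constraint. *IEEE Transactions on Information Theory* 15.

Warmuth, M.K., Kuzmin, D., 2008. Randomized online PCA algorithms with regret bounds that are logarithmic in the dimension. *Journal of Machine Learning Research* 9.

Wyner, A.D., 1968. On the Schalkwijk–Kailath coding scheme with a peak energy constraint. *IEEE Transactions on Information Theory* 14.

Xiang, Y., Kim, Y.-H., 2013. Gaussian channel with noisy feedback and peak energy constraint. *IEEE Transactions on Information Theory* 59.

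Zigangirov, K.Sh., 1970. Upper bounds for the error probability for channels with feedback. *Problems of Information Transmission* 6.

## A Appendix: Mathematical Proofs

### A.1 Proof of Proposition 3.1

Fix a code and numbers $a,\sigma,r>0$. Let $W_m$ be the law of the outputs under message $m$. Let $V_m$ be their law when the same encoder is used on the channel $Y_i=aX_i+\sigma e_i$. Let $G\triangleq\mathscr N(0,r^2I_n)$. Under $V_m$,
$$
\log\frac{dV_m}{dW_m}=\frac n2\big(\sigma^2-1-\log\sigma^2\big)+\frac{(a-1)^2}2\sum X_i^2+N_1,
$$
$$
\log\frac{dV_m}{dG}=\frac n2\Big(\frac{\sigma^2}{r^2}-1-\log\frac{\sigma^2}{r^2}\Big)+\frac{a^2}{2r^2}\sum X_i^2+N_2,
$$
where
$$
N_1\triangleq\frac{\sigma^2-1}2\sum(e_i^2-1)+(a-1)\sigma\sum X_ie_i,\qquad N_2\triangleq\frac{\sigma^2-r^2}{2r^2}\sum(e_i^2-1)+\frac{a\sigma}{r^2}\sum X_ie_i .
$$
Let $J_1$ and $J_2$ be the sums of the first two terms in the two log-likelihood ratios, with $\sum X_i^2$ replaced by $\mathcal E$. By Assumption 2.1, the ratios are at most $J_1+N_1$ and $J_2+N_2$. Since $X_i$ is determined by the past, $\mathbb E(\sum X_ie_i)^2=\mathbb E\sum X_i^2\le\mathcal E$.

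Let $\zeta^2$ be an upper bound for $\mathbb EN_1^2$ and $\mathbb EN_2^2$ under every $V_m$. Each of $N_1$ and $N_2$ exceeds $2\zeta$ with probability at most $1/4$. Put $\mathcal D_m\triangleq\{\widehat m=m\}$. Then
$$
V_m(\mathcal D_m)\le\tfrac14+e^{J_2+2\zeta}G(\mathcal D_m),\qquad W_m(\mathcal D_m^c)\ge e^{-J_1-2\zeta}\big(V_m(\mathcal D_m^c)-\tfrac14\big).
$$
Averaging over $m$ and using $\sum_mG(\mathcal D_m)=1$, we obtain
$$
M\ge4e^{J_2+2\zeta}\quad\Longrightarrow\quad\mathbb P(\widehat m\ne m)\ge\tfrac14e^{-J_1-2\zeta}.\tag{A.1}
$$

(i) For $R'\in[R/2,R]$, take $\beta$ and $r$ as in (3.1) at rate $R'$. Set $a=r\beta/\sqrt P$ and $\sigma^2=r^2(1-\beta^2)$. Then $J_2=nR'$ and, by (3.1),
$$
J_1=n\Big[\frac{r^2-1}2-\log r+R'-r\beta\sqrt P+\frac P2\Big]=nE_{\rm sp}(R').
$$
We may take $\zeta=K\sqrt n$, uniformly in $R'$. Apply (A.1) with $R'=R-(2\zeta+\log4)/n$. The claim follows because $E_{\rm sp}$ is Lipschitz on $[R/2,R]$.

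(ii) Take $\sigma=r=1$ and $a=\sqrt{2\varrho'}$ with $0<\varrho'<\varrho$. Then $J_1=(1-a)^2\mathcal E/2$ and $J_2=\varrho'\mathcal E$, and we may take $\zeta=\sqrt{\mathcal E}$. None of these depends on $n$. Apply (A.1), let $\mathcal E\to\infty$, and then let $\varrho'\uparrow\varrho$. ∎

### A.2 Proof of Lemma 4.1

(i) The map $w\mapsto\sum_mf(Q_m-w)$ is continuous and nonincreasing, with limits $M/2>1$ and $0$. At any point where it equals one, some term is below $1/2$, so the map is strictly decreasing there. Hence $\nu$ is unique.

The level $\nu$ is nondecreasing in each $Q_m$, and adding a constant to every $Q_m$ adds that constant to $\nu$. It is therefore Lipschitz in $Q$. The objective in (4.1) is convex with derivative $1-\sum_mf(Q_m-w)$, so $\nu$ minimizes it. The remaining claims follow from $0<f\le1/2$ and from $f(u)\ge\gamma/2$ for $u\ge0$.

(ii) Evaluate (4.1) for $Q+\Delta$ at $w=\nu+\max_m\Delta_m$, and use that $F$ is increasing.

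(iii) Take $w=\gamma^{-1}\log M$. Then $MF(-w)=Me^{-\gamma w}/2=1/2$.

(iv) If $m\ne\widehat m$, then $u_m<u^*$. Otherwise $p_m=p_{\widehat m}=1/2$, which is impossible because a third message has positive mass.

For $u\le0$ we have $e^u\le e^{\gamma u}=(2/\gamma)f(u)$. For $0\le u\le u^*$ we have $e^u\le(2/\gamma)e^{u^*}f(u)$. Thus
$$
\sum_{m\ne\widehat m}e^{Q_m}\le(2/\gamma)\,e^{\nu+u^*}\sum_mp_m=(2/\gamma)\,e^{\nu+u^*}.
$$
Finally, $\nu\le\Psi(Q)$ because $F\ge0$, and $u^*\le1/(2\epsilon)$. ∎

### A.3 Proof of Lemma 4.2

Let $q_1,q_2,q_3$ be the masses of the three groups, in order. They sum to one and none exceeds $1/2$, so $|q_1-q_2|\le q_3\le q_1+q_2$. Also $q_2>0$, and $q_1>0$ because $p_1\le1/2$ forces $j\ge2$.

There is therefore a unique $\theta\in[0,\pi]$ with $q_1^2+q_2^2+2q_1q_2\cos\theta=q_3^2$. Give the first group the vector $(\cos\theta,\sin\theta)$ and the second the vector $(1,0)$. The weighted sum of these two vectors has norm $q_3$. If the third group is nonempty, give it the unit vector opposite to that sum. Each step is Borel in $Q$. ∎

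### A.4 Proof of Proposition 4.1

We use two elementary facts.

First, by symmetry, $\mathbb Ee^{\gamma a\langle y,\xi\rangle}=\mathbb E\cosh(\gamma a\langle y,\xi\rangle)$, which is nondecreasing in $a\ge0$. In particular,
$$
1\le\mathbb Ee^{\gamma\lambda\langle y,\xi\rangle}\le g(y)\le e^{\gamma A|y|},\qquad\Lambda\ge1.\tag{A.2}
$$

Second,
$$
e^{F_0(u)}\le1+e^{\gamma u}\qquad(u\in\mathbb R).\tag{A.3}
$$
To see this, put $x=e^{\gamma u}$. For $x\le1$ the left side is $e^{x/2}\le1+x$. For $x\ge1$ it is $\sqrt{ex}\le2\sqrt x\le1+x$.

**Step 1: large outputs.** By Lemma 4.1(ii), $\Psi(Q+\Delta)-\Psi(Q)\le A|\mathbf Y|$. Since $2A|\mathbf Y|\le4A^2+|\mathbf Y|^2/4$,
$$
\mathbb E\big[e^{A|\mathbf Y|};\,A|\mathbf Y|>b\big]\le e^{-b}\,\mathbb Ee^{2A|\mathbf Y|}\le e^{-b+4A^2}\,2^{(d+2)/2}\le1.\tag{A.4}
$$

In Steps 2–4 we fix $\mathbf Y=(Y',Y'')\in\mathbb R^2\times\mathbb R^d$ with $A|\mathbf Y|\le b$, and we fix the vectors $\xi_m$. Put
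$$
z\triangleq A\langle Y',\bar\omega\rangle,\qquad\eta_m\triangleq\lambda\langle Y'',\xi_m\rangle .
$$
Then $|z|$, $|\eta_m|$ and $|\Delta_m|$ are all at most $b$. For $m\notin H$ we have $\Delta_m=z+\eta_m$. By Lemma 4.2,
$$
\sum_{m\in H}p_m\Delta_m=-Dz.\tag{A.5}
$$
For any $c\in[0,b]$, evaluating (4.1) at $w=\nu+z+c$ gives
$$
\Psi(Q+\Delta)-\Psi(Q)\le z+c+\sum_m\big[F(u_m+\tau_m)-F(u_m)\big],\qquad\tau_m\triangleq\Delta_m-z-c.\tag{A.6}
$$

**Step 2: messages in $H$.** Here $u_m>3b\ge|\tau_m|$, so the segment from $u_m$ to $u_m+\tau_m$ lies in $(0,\infty)$. On that half-line $f$ is Lipschitz with constant $\epsilon$. Therefore
$$
F(u_m+\tau_m)-F(u_m)\le p_m\tau_m+\tfrac92\epsilon b^2.
$$
By (A.5),
$$
z+c+\sum_{m\in H}p_m\tau_m=z+c-Dz-(1-D)(z+c)=Dc\le c .
$$

**Step 3: messages outside $H$.** Here $\tau_m=\eta_m-c\le b$ and $u_m\le3b$. Put $\bar u_m\triangleq\min\{u_m,0\}$. Since $f_0$ is nondecreasing, and constant on $[0,\infty)$,
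$$
F_0(u_m+\tau_m)-F_0(u_m)\le F_0(\bar u_m+\tau_m)-F_0(\bar u_m)\le F_0(\bar u_m+\eta_m-c).
$$
Since $0\le F_1(u)\le\epsilon u_+^2/2$ and $u_m+\tau_m\le4b$,
$$
F_1(u_m+\tau_m)-F_1(u_m)\le8\epsilon b^2\,\mathbf 1\{u_m+\tau_m>0\}.
$$
If $u_m+\tau_m>0$, then either $u_m>0$ or $\bar u_m+\eta_m>c$. By Lemma 4.1(i), at most $2/\gamma$ messages have $u_m>0$, counting those in $H$. Combining these bounds with (A.6) and Step 2 gives
$$
\Psi(Q+\Delta)-\Psi(Q)\le h(c)+8\epsilon b^2\Big(\frac2\gamma+N(c)\Big),\tag{A.7}
$$
where
$$
h(c)\triangleq c+\sum_{m\notin H}F_0(\bar u_m+\eta_m-c),\qquad N(c)\triangleq\#\{m\notin H:\bar u_m+\eta_m>c\}.
$$

**Step 4: the choice of $c$.** Put $c_0\triangleq\gamma^{-1}\log g(Y'')$, which lies in $[0,b]$ by (A.2). Let $c$ minimize $h$ on $[c_0,b]$. The derivative of $h$ is
$$
h'(c)=1-\sum_{m\notin H}f_0(\bar u_m+\eta_m-c).
$$
We also have
$$
\sum_mf_0(\bar u_m)=\sum_mf_0(u_m)\le\sum_mp_m=1.\tag{A.8}
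$$
If $c<b$, then $h'(c)\ge0$ by minimality. If $c=b$, then $h'(c)\ge0$ by (A.8), because $\eta_m\le b$.

Each message counted in $N(c)$ contributes $\gamma/2$ to the sum in $h'(c)$. Hence $N(c)\le2/\gamma$. Since $h(c)\le h(c_0)$, (A.7) yields
$$
\Psi(Q+\Delta)-\Psi(Q)\le h(c_0)+32\epsilon b^2/\gamma .\tag{A.9}
$$

**Step 5: averaging.** By (A.3),
$$
e^{h(c_0)}\le g(Y'')^{1/\gamma}\prod_{m\notin H}\Big(1+e^{\gamma\bar u_m}\,\frac{e^{\gamma\eta_m}}{g(Y'')}\Big).
$$
The set $H$ and the numbers $\lambda$ and $\bar u_m$ depend only on $Q$. Given $\mathbf Y$, the factors in the product are therefore independent. By (A.2), the $m$-th factor has conditional mean at most $1+e^{\gamma\bar u_m}$. By (A.8), $\sum_me^{\gamma\bar u_m}\le2/\gamma$. Thus
$$
\mathbb E\big[e^{h(c_0)}\,\big|\,\mathbf Y\big]\le e^{2/\gamma}g(Y'')^{1/\gamma}.
$$
Together with (A.4) and (A.9), this gives
$$
\mathbb Ee^{\Psi(Q+\Delta)-\Psi(Q)}\le1+\Lambda e^{(2+32\epsilon b^2)/\gamma}\le\Lambda e^{(3+32\epsilon b^2)/\gamma}.
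$$
The last step uses $\Lambda\ge1$ and $2\le e^{1/\gamma}$. ∎

### A.5 Proof of Theorem 4.1

Run Algorithm 1 for $T$ rounds and use the least-squares decoder. By Lemmas 4.1(i) and 4.2, the signals are jointly Borel in the past outputs and the vectors $\xi_{m,t}$.

Average (2.1) over these vectors. Under the resulting product law, $\mathbf Y_t$ and $(\xi_{m,t})_m$ are independent of each other and of $Q^{(t-1)}$. Proposition 4.1 therefore applies conditionally in each round. With Lemma 4.1(iii),
$$
\mathbb E\exp\Psi\big(Q^{(T)}\big)\le e^{1/2}M^{1/\gamma}\Lambda^T\exp\{T(3+32\epsilon b^2)/\gamma\}.
$$
By Lemma 4.1(iv) and $2e^{1/2}\le4$, the average error probability is at most
$$
\frac4\gamma\,M^{1/\gamma-1}\big(e^{-A^2/2}\Lambda\big)^T\exp\Big\{\frac{3T}\gamma+\frac{32\epsilon b^2T}\gamma+\frac1{2\epsilon}\Big\}.
$$
Choose $\epsilon=\sqrt\gamma/(8b\sqrt T)$. Each of the last two terms in braces then equals $4b\sqrt{T/\gamma}$. Some realization of the $\xi_{m,t}$ does at least as well as the average, and every realization satisfies Assumption 2.1. ∎

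### A.6 Proof of Lemma 4.3

We compare the sphere with a Gaussian law, in the spirit of Gallager (1965). Put $\kappa\triangleq e^{2R}$ and let $U\sim\mathscr N(0,(P/\kappa)I_d)$. Condition on $|U|$ and use the monotonicity in the radius noted before (A.2). This gives
$$
\exp\Big(\frac{\gamma^2P|y|^2}{2\kappa}\Big)=\mathbb Ee^{\gamma\langle y,U\rangle}\ge\mathbb P(|U|\ge A)\,g(y)=\mathbb P(\chi_d^2\ge d\kappa)\,g(y).
$$
By (3.3), $1-\gamma P/\kappa=r^{-2}>0$. Raising the display to the power $1/\gamma$ and integrating against the standard normal law, we obtain
$$
\Lambda\le r^d\,\mathbb P(\chi_d^2\ge d\kappa)^{-1/\gamma}.
$$

For $d\ge2$, Stirling's bound gives $2^{d/2}\Gamma(d/2)\le2\sqrt\pi\,d^{(d-1)/2}e^{-d/2+1/12}$. Integrating the chi-square density over $[d\kappa,d\kappa+2]$ therefore gives
$$
\mathbb P(\chi_d^2\ge d\kappa)\ge\frac{2(d\kappa)^{d/2-1}e^{-d\kappa/2-1}}{2^{d/2}\Gamma(d/2)}\ge\frac{\exp\{-\frac d2(\kappa-1-\log\kappa)\}}{6\kappa\sqrt d}.
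$$
By (3.1) and (3.3),
$$
\frac{\kappa-1}{2\gamma}=\frac{\beta^2P}{2(1-r^{-2})}=\frac{r\beta\sqrt P}2 .
$$
Since $\log\kappa=2R$, it follows that
$$
\log\Lambda\le d\Big[\log r+\frac{r\beta\sqrt P}2-\frac R\gamma\Big]+\frac1\gamma\log\big(6\kappa\sqrt d\big).
$$
Subtract this from $A^2/2=dP/2$ and use (3.2). ∎

### A.7 Proof of Theorem 5.1

The upper bound follows from $\mathsf P_T\ge\mathsf P_n$ and Proposition 3.1(i).

For the lower bound, take $d=\lfloor n/T\rfloor-2\ge2$, $A^2=dP$ and $\gamma=\gamma(R)$. Use Algorithm 1, and send zero in the remaining $n-T(d+2)$ channel uses. The energy is $TdP\le nP$. Moreover,
$$
n-3T\le Td\le n,\qquad b\le(4P+1)\,n/T,\qquad\log M_n\le nR+1 .
$$
Write $\rho\triangleq1/\gamma-1$. Theorem 4.1 and Lemma 4.3 give
$$
\log\mathsf P_T(n,M_n,nP)\le\rho nR-Td\big[E_{\rm sp}(R)+\rho R\big]+KT\log n+Kn/\sqrt T .
$$
Replacing $Td$ by $n$ changes the right side by at most $KT$. The terms in $\rho$ then cancel, which proves the claim. ∎

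### A.8 Proofs of Corollaries 5.1 and 5.2

For Corollary 5.1(i), apply Theorem 5.1 with $T=\lfloor(n/\log n)^{2/3}\rfloor$, and use $\mathsf P_n\le\mathsf P_T$ together with Proposition 3.1(i). For part (ii), keep $T$ fixed, divide by $n$, and let $n\to\infty$.

For Corollary 5.2, the upper bound is Proposition 3.1(ii). For the lower bound, fix $\varrho'\in(\varrho,1/2)$. Take $P$ so small that $R\triangleq\varrho'P<C$, and put $n=\lfloor\mathcal E/P\rfloor$. For large $\mathcal E$ we have $\lceil e^{\varrho\mathcal E}\rceil\le M_n$ and $nP\le\mathcal E$. By monotonicity and Corollary 5.1(i), the lower limit is at least $E_{\rm sp}(\varrho'P)/P$.

As $P\downarrow0$,
$$
\beta\sqrt P=P\sqrt{2\varrho'}+O(P^2),\qquad r=1+\tfrac12\beta\sqrt P+O(P^2).
$$
Hence, by (3.2),
$$
\frac{E_{\rm sp}(\varrho'P)}P\longrightarrow\frac12+\varrho'-\sqrt{2\varrho'}=\frac12\big(1-\sqrt{2\varrho'}\big)^2 .
$$
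Letting $\varrho'\downarrow\varrho$ completes the proof. ∎
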